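# Koszul duality between Higgs and Coulomb branches for arbitrary gauge groups

Claude

*Autonomous unpublished manuscript*

**Abstract.** For every connected reductive group $G$ and every representation $V$, we prove that the integral category $\mathcal O$ of the quantized Coulomb branch is Koszul dual, in the dg sense, to the principal part of category $\mathcal O$ of the Higgs branch. No smoothness or genericity is assumed. The main tool is a Kirwan surjectivity theorem for Ext groups of equivariant $D$-modules. For every Nakajima quiver variety the principal part is all of category $\mathcal O$. We deduce the Koszulity conjecture of Braden, Licata, Proudfoot and Webster for Higgs branches at integral parameters, and Lusztig's microlocal characterization of his perverse sheaves for all acyclic quivers.

## 1. Introduction

Braden, Licata, Proudfoot and Webster proved that Gale dual hyperplane arrangements have Koszul dual algebras [BLPW1]. They presented this as the abelian case of a duality between Higgs and Coulomb branches, later formulated as symplectic duality [BLPW2]. We prove the Koszul duality for arbitrary gauge groups.

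### 1.1. Setting

Let $G$ be a connected complex reductive group, $V$ a finite-dimensional representation, and $\xi$ a character of $G$. A *flavor* is a connected reductive group $\tilde G$ acting on $V$, with a surjective character $\chi$ whose kernel is $G$.

Fix maximal tori $T\subset\tilde T$ with Weyl group $W$, and extend $\xi$ to a rational character of $\tilde G$. Let $\mathcal T$ be the set of cocharacters $\gamma$ of $\tilde T$ with $\langle\chi,\gamma\rangle=1$. The group $\tilde G$ acts on
$$X=T^*V=V\oplus(V^*\otimes\chi^{-1}),$$
and $\mu:X\to\mathfrak g^*$ denotes the moment map.

For a cocharacter $\gamma$, write $V_{\gamma\ge0}$ and $X_{\gamma\ge0}$ for the sums of the nonnegative weight spaces, and $P_\gamma\subset G$ for the corresponding parabolic. For $\gamma\in\mathcal T$, the space $X_{\gamma\ge0}$ is the conormal bundle of $V_{\gamma\ge0}$. The *Lusztig sheaf* $\mathcal L_\gamma$ is the direct image of the constant sheaf under $G\times_{P_\gamma}V_{\gamma\ge0}\to V$. It is semisimple, and its singular support satisfies
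$$SS(\mathcal L_\gamma)\subset G\cdot X_{\gamma\ge0}.\tag{1.1}$$

Let $\mathcal S$ be the finite set of simple perverse sheaves that occur in some $\mathcal L_\gamma$. Put
$$\mathbf S=\bigoplus_{S\in\mathcal S}S,\qquad E=\operatorname{Ext}^*_G(\mathbf S,\mathbf S).$$
We identify constructible complexes with regular holonomic ones.

**The Higgs side.** A point of $X$ is *unstable* if it lies in $X_{\nu\ge0}$ for a cocharacter $\nu$ of $G$ with $\langle\xi,\nu\rangle>0$. Otherwise it is *semistable*. Let $\mathcal D=\mathcal D(G,V)$ be the bounded derived category of $D$-modules on the stack $V/G$ with coherent cohomology. An object is *unstable* if its singular support is.

Following [MN1, W1], the derived category of the quantized Higgs branch is
$$\mathcal D_\xi=\mathcal D/\{\text{unstable objects}\}.$$
It inherits a $t$-structure. We write $\operatorname{Ext}_\xi^*$ for graded morphisms in it.

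Choose a rational central element of $\operatorname{Lie}\tilde G$ on which $\chi$ equals $1$, and let $m\in\operatorname{End}V$ be its action plus $\frac12\mathrm{id}_V$. Let $h$ be the corresponding vector field. We use two Serre subcategories of the heart of $\mathcal D_\xi$:

- $\mathcal O_H$ is generated by the modules on which $h$ acts locally finitely and whose semistable singular support lies in $\bigcup_{\gamma\in\mathcal T}G\cdot X_{\gamma\ge0}$.
- The *principal part* $\mathcal O_H^\circ\subset\mathcal O_H$ is generated by $\mathcal S$.

They can differ for singular Higgs branches, already when $G$ is a torus [W1].

**The Coulomb side.** Let $A_C$ be the quantized Coulomb branch of [BFN], specialized at $\hbar=1$ and at our flavor. It contains the $W$-invariant polynomials on the complex affine span of $\mathcal T$. An *integral weight module* is a finitely generated $A_C$-module that is the sum of its generalized weight spaces at points of $\mathcal T/W$. We normalize loop rotation so that the fixed space of $\gamma$ on $V[[t]]$ is $V_{\gamma\ge0}$. We need one known fact about $A_C$.

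**Theorem 1.1** (Webster [W1, §4], [W3, §4]). *Integral weight modules are equivalent to finite-dimensional nilpotent $E$-modules. The simple module attached to $S\in\mathcal S$ has a nonzero $\gamma$-weight space if and only if $S$ occurs in $\mathcal L_\gamma$.*

Here "nilpotent" means that $E^{>0}$ acts nilpotently. The category $\mathcal O_C$ consists of the integral weight modules on whose weights $\xi$ is bounded above.

### 1.2. Previous results

The abelian duality is proved in [BLPW1, BLPW3]. For general $(G,V)$, Webster [W1, Theorem A] constructs a fully faithful functor from the quadratic dual of graded $\mathcal O_C$ to the graded Higgs category $\mathcal O$.

His equivalence theorem and his description of the derived category [W2, Theorem 2.25] require a hypothesis $(\dagger)$, and his Koszulity theorem [W2] is similarly conditional. The hypothesis is known for smooth hypertoric varieties and for quivers of type ADE or affine type A. For other quivers he notes that it would follow from an unpublished theorem of Baranovsky and Ginzburg. For general groups he derives its assertion about unstable sheaves from a conjecture on cuspidal data [W1, Conjecture 2.54 and Lemma 2.55].

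McGerty and Nevins [MN1] construct recollements along the unstable strata, without computing the resulting Ext algebras. Varagnolo and Vasserot [VV] use microlocal restriction to construct the Hikita comparison map for quivers.

### 1.3. Results

A *semisimple complex* will mean a finite sum of shifts of simple equivariant perverse sheaves of geometric origin.

**Theorem A (Kirwan surjectivity for Ext groups).** *For any $G,V,\xi$ and any semisimple complexes $K,K'$ on $V/G$, the map*
$$\operatorname{Ext}^*_G(K,K')\longrightarrow\operatorname{Ext}^*_\xi(K,K')$$
*is surjective. Its kernel consists of the morphisms that factor through an unstable semisimple complex.*

**Theorem B (Koszul duality).** *Let $G,V,\xi$ and the flavor be arbitrary. Let $\bar E=\operatorname{Ext}^*_\xi(\mathbf S,\mathbf S)$ be the Ext algebra of the simple objects of $\mathcal O_H^\circ$.*

1. *$\mathcal O_C$ is equivalent to the category of finite-dimensional nilpotent $\bar E$-modules.*
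2. *The dg endomorphism algebra of $\mathbf S$ in $\mathcal D_\xi$ is formal. The subcategory of $\mathcal D_\xi$ with cohomology in $\mathcal O_H^\circ$ is equivalent to the category $\operatorname{Perf}(\bar E)$ of perfect dg modules.*

**Theorem C (smooth Higgs branches).** *Suppose that $G$ acts freely on $\mu^{-1}(0)^{ss}$, with quotient $M$.*

1. *If $H^*(BG;\mathbb Q)\to H^*(M;\mathbb Q)$ is surjective, then $\mathcal O_H=\mathcal O_H^\circ$ for every flavor. By [MN3], this applies to all Nakajima quiver varieties with generic stability condition.*
2. *Suppose that $M$ is a conical symplectic resolution and that $\vartheta:\mathbb C^*\to\operatorname{Aut}_G(V)$ has finitely many fixed points on $M$. Take the flavor $G\times\mathbb C^*$, acting through a large power of $\vartheta$. Then $\mathcal O_H^\circ$ is the category $\mathcal O_g$ of [BLPW2] for the untwisted quantum Hamiltonian reduction. The categories $\mathcal O_g$ and $\mathcal O_C$ are Koszul, and are Koszul dual to each other.*

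**Corollary D.** *For any acyclic quiver and any dimension vector, every simple equivariant perverse sheaf with singular support in Lusztig's nilpotent variety is one of Lusztig's canonical basis sheaves.*

This was conjectured in [Lu, §13.7] and was known in finite and affine type; see [He].

We do not treat non-integral parameters, or symplectic resolutions that are not Higgs branches, so the Koszulity conjecture of [BLPW2] is not settled in full. We also leave open whether $\mathcal O_H=\mathcal O_H^\circ$ for every smooth $M$.

## 2. Unstable $D$-modules are induced

The local analysis in this section is modeled on [MN2] and, for coherent sheaves, on [HL].

### 2.1. Induction and restriction

Fix a cocharacter $\nu$ of $T$. Subscripts such as $>0$ now refer to $\nu$-weights. Let $P=P_\nu$, with Levi factor $L$, and put $d=\dim G/P$. Consider
$$V/G\xleftarrow{\ p\ }V_{\ge0}/P\xrightarrow{\ q\ }V_0/L,\qquad I=p_*q^*,\qquad R=q_*p^!.$$
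The map $p$ is proper, and $q$ is smooth with contractible fibers. Thus $q^*$ is fully faithful and $I$ is left adjoint to $R$. The estimate for proper direct images gives
$$SS(IB)\subset G\cdot\big(SS(B)\times X_{>0}\big).\tag{2.1}$$

Both functors preserve regular holonomic complexes. On these, $I$ has a left adjoint $R'$, which up to shift is the Verdier conjugate of $R$. All three functors preserve semisimple complexes, by the decomposition theorem [BBD] and Braden's theorem [Br].

Choose weight coordinates on $V$. Let $\mathfrak m\subset D(V)$ be spanned by the coordinates on $V_{<0}$ and the partial derivatives along $V_{>0}$. These operators commute, and their symbols generate the ideal of $X_{\ge0}$. Up to shift, the complex underlying $RN$ is the Koszul complex $\Lambda^\bullet\mathfrak m^*\otimes N$.

For a module $N$ with a $G$-stable good filtration there is a convergent spectral sequence
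$$H^i(\mathfrak m,\operatorname{gr}N)\Longrightarrow\operatorname{gr}H^i(\mathfrak m,N).\tag{2.2}$$
Its differentials are $\mathbb C[X_0]$-linear and preserve $\nu$-weights. Coordinates on $X_{>0}$ have negative weights, so each weight space on the left is finite over $\mathbb C[X_0]$. The right side lies in a single weight, because $RN$ is equivariant and $\nu$ acts trivially on $V_0$. Hence $R$ preserves coherence.

Say that a $D(V_0)$-module $N'$ *vanishes at* $z\in X_0$ if each element is killed by an operator whose principal symbol is nonzero at $z$. For coherent $N'$ this means $z\notin SS(N')$. Such modules form a Serre subcategory.

If $N'$ has a compatible exhaustive filtration that is bounded below, then
$$N'\text{ vanishes at }z\iff(\operatorname{gr}N')_z=0.\tag{2.3}$$
For the forward direction, take symbols. For the converse, lower the filtration degree of an element repeatedly.

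### 2.2. The Kirwan–Ness strata

We recall the stratification of the unstable locus [Ki, Ho]. There are closed $G$-stable sets
$$\varnothing=C_0\subset C_1\subset\dots\subset C_r=X^{us}.$$
For each $a$ there is a cocharacter $\nu=\nu_a$ with $\langle\xi,\nu\rangle>0$, and an open set $Z\subset X_0$ which is the semistable locus for some character of $L$. With $Y=Z\times X_{>0}$, they satisfy:

- **(K1)** $X_{\ge0}\subset C_a$ and $X_{\ge0}\smallsetminus Y\subset C_{a-1}$.
- **(K2)** The map $G\times_PY\to C_a\smallsetminus C_{a-1}$ is an isomorphism.

In particular,
$$gX_{\ge0}\cap Y=\varnothing\qquad\text{for }g\notin P.\tag{2.4}$$

Let $\mathcal D_a\subset\mathcal D$ consist of the objects with singular support in $C_a$. Fix $a$, and write $I=I_a$, $R=R_a$.

**Lemma 2.1.** *Let $N$ be a coherent equivariant $D(V)$-module and let $z\in Z$.*

1. *If $z\notin SS(N)$, then every $H^i(\mathfrak m,N)$ vanishes at $z$.*
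2. *If $z\in SS(N)\subset C_a$, then $H^i(\mathfrak m,N)$ vanishes at $z$ for $i<d$, and $H^d(\mathfrak m,N)$ does not.*

*Proof.* Put $F=\operatorname{gr}N$. Since $z$ is $\nu$-fixed, a $\nu$-invariant function separates it from any closed $\nu$-stable set not containing it. Such a function is congruent modulo $\mathfrak m$ to its restriction to $X_0$. Together with (2.2) and (2.3), this proves (1).

For (2), the map $\mathfrak g_{<0}\to X_{<0}$, $y\mapsto yz$, is injective by (K2). Choose $d$ of the generators of $\mathfrak m$ that restrict to coordinates on its image. Let $\mathfrak m_1$ be their span, $\mathfrak m_2$ the span of the remaining generators, and $H\subset X$ the zero set of $\mathfrak m_1$.

Near $z$, the set $C_a$ is smooth and transverse to $H$, so $H\cap C_a$ agrees with $Y$. We can therefore choose a $\nu$-invariant function $f$ with $f(z)\ne0$ such that, on $\{f\ne0\}$:

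- $H\cap C_a\subset X_{\ge0}$;
- $\mathfrak g_{<0}x$ is complementary to $H$ for every $x\in H$.

The action map $\exp(\mathfrak g_{<0})\times H\to X$ is then étale at these points $(1,x)$. By equivariance, the pullback of $F$ is pulled back from $H$. Hence the Koszul cohomology of $\mathfrak m_1$ on $F_f$ is concentrated in degree $d$. With $F_1=F_f/\mathfrak m_1F_f$, we obtain
$$H^{d+i}(\mathfrak m,F)_z=H^i(\mathfrak m_2,F_1)_z\otimes\det\mathfrak m_1^*,$$
where localization is over $\mathbb C[X_0]$. This gives the vanishing below degree $d$.

The module $F_1$ is supported on $X_{\ge0}$, so a power of $\mathfrak m$ kills it. Its weights are therefore bounded above. Also $(F_1)_z\ne0$. Since $\mathfrak m_2$ has positive weights, the highest weight of $(F_1)_z$ occurs in $H^0(\mathfrak m_2,F_1)_z$ and in no higher cohomology group. It therefore survives in (2.2). ∎

Call $B\in\mathcal D(L,V_0)$ *negligible* if $SS(B)\cap Z=\varnothing$.

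**Proposition 2.2.**

1. *$I$ takes values in $\mathcal D_a$ and sends negligible objects to $\mathcal D_{a-1}$. The functor $R$ sends $\mathcal D_{a-1}$ to negligible objects.*
2. *The cone of $B\to RIB$ is negligible for every $B$.*
3. *If $N\in\mathcal D_a$ and $RN$ is negligible, then $N\in\mathcal D_{a-1}$.*
4. *If $N\in\mathcal D_a$, the cone of $IRN\to N$ lies in $\mathcal D_{a-1}$.*

*Proof.* (1) follows from (2.1), (K1) and Lemma 2.1(1).

(2) We may assume that $B$ is a module. Up to shift, $IB$ is the direct image along $G/P$ of a $D$-module $\mathcal F$ on $G/P\times V$. By base change, $RIB$ is the de Rham cohomology over $G/P$ of $\Lambda^\bullet\mathfrak m^*\otimes\mathcal F$. The unit is the map from cohomology with supports at $eP$. Its cone is thus the cohomology over $G/P\smallsetminus\{eP\}$.

Compute this cone with a finite Čech–de Rham complex, using affine open sets $\Omega$ over which $G\to G/P$ has a section. The module $\mathcal F(\Omega\times V)$ is finitely generated over $\mathbb C[\Omega]\otimes D(V)$. Its associated graded is supported on
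$$\{(gP,x):x\in gX_{\ge0}\}.$$
By (2.4), the Koszul cohomology of this associated graded is supported over $X_0\smallsetminus Z$. By (2.3), the cohomology of the cone vanishes at every point of $Z$.

(3) Suppose $N\notin\mathcal D_{a-1}$. The closed $G$-stable set $SS(N)$ meets $Y$, so it contains a point $z\in Z$. Let $j$ be minimal with $z\in SS(H^jN)$. By Lemma 2.1, $H^{j+d}(\mathfrak m,N)$ does not vanish at $z$.

(4) The cone lies in $\mathcal D_a$. By (2) and the triangle identity, $R$ sends it to a negligible object. Apply (3). ∎

**Corollary 2.3.** *Let $\mathcal C\subset\mathcal D$ be a thick subcategory stable under all $I_bR_b$. Then $\mathcal C/(\mathcal C\cap\mathcal D_a)\to\mathcal D/\mathcal D_a$ is fully faithful.*

*Proof.* Consider the objects $N$ with the following property: every map $N\to K$ with $K\in\mathcal C$ is killed by some $K\to K_1$ whose cone lies in $\mathcal C\cap\mathcal D_a$.

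This class is closed under shifts and extensions. By adjunction it contains $I_bB$ for $b\le a$: take $K_1$ to be the cone of $I_bR_bK\to K$. By Proposition 2.2(4) it contains $\mathcal D_a$.

Thus every map from $\mathcal D_a$ to $\mathcal C$ factors through $\mathcal C\cap\mathcal D_a$. This is Verdier's criterion for full faithfulness. ∎

## 3. Proof of Theorem A

The argument is a microlocal version of the Atiyah–Bott lemma [AB]. We use induction on $\dim V$, for all groups and characters at once.

Write $\operatorname{Hom}_a^*$ for graded morphisms in $\mathcal D/\mathcal D_a$. Fix $a$, and write $\operatorname{Hom}_Z^*$ for graded morphisms in $\mathcal D(L,V_0)$ modulo negligible objects. By Corollary 2.3, applied to $G$ and to $L$, we may compute both using only constructible complexes.

By Proposition 2.2(1) and Verdier duality, the adjunctions $R'\dashv I\dashv R$ descend to the quotients by $\mathcal D_{a-1}$ and by negligible objects.

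**Step 1: an exact sequence.** Let $\varepsilon:IRK'\to K'$ be the counit. By Proposition 2.2(2), $R\varepsilon$ is invertible modulo negligible objects. Modulo $\mathcal D_{a-1}$, the cone of $\varepsilon$ is therefore right orthogonal to all induced objects. By Proposition 2.2(4), it is right orthogonal to $\mathcal D_a$. This gives a long exact sequence
$$\cdots\to\operatorname{Hom}^*_{a-1}(K,IRK')\xrightarrow{\varepsilon_*}\operatorname{Hom}^*_{a-1}(K,K')\to\operatorname{Hom}^*_a(K,K')\to\cdots\tag{3.1}$$

We claim that $\varepsilon_*$ is injective. Put $B=RK'$ and suppose that $f:K\to IB$ satisfies $\varepsilon f=0$; shifts are absorbed into $K$. Then $Rf=0$. Write $f=I(g)\circ\eta$, where $\eta:K\to IR'K$ is the unit and $g\in\operatorname{Hom}_Z(R'K,B)$. We must show that $g=0$.

**Step 2: the Euler class $e(V/V_0)\in H^*(BL)$ kills $g$.** Let $s:V_0/L\to V_{\ge0}/P$ be the natural map. The contraction lemma gives $q_*\cong s^*$, and $q_!\cong s^!$ up to shift.

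The map $p$ is a closed embedding followed by a smooth map of relative dimension $d$. So there is a natural map $p^!\to p^*[2d]$. Define
$$\mathrm{ev}:RI\cong s^*p^!p_*q^*\longrightarrow s^*p^*p_*q^*[2d]\longrightarrow s^*q^*[2d]=[2d].$$
Its source and target preserve negligible objects, so $\mathrm{ev}$ descends to the quotient. By naturality,
$$0=\mathrm{ev}_B\circ Rf=g\circ\theta,\qquad\theta=\mathrm{ev}_{R'K}\circ R\eta.$$
The morphism $\theta$ exists before passing to the quotient. It is the composite
$$s^*p^!K\xrightarrow{\theta_1}s^*p^*K[2d]\xrightarrow{\theta_2}s^*q^*R'K[2d].$$

The cone of $\theta_1$ is the restriction of a direct image from $V\smallsetminus V_{\ge0}$. The $L$-equivariant class $e(V_{<0})$ vanishes on that open set, so it acts by zero on this cone.

Let $C$ be the cone of $p^*K\to q^*R'K$. Since $q^*$ is fully faithful, $q_!C=0$, and hence $s^!C=0$. So $s^*C$ is the restriction of a direct image from $V_{\ge0}\smallsetminus V_0$. The class $e(V_{>0})$ therefore acts by zero on the cone of $\theta_2$.

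Now $g\theta_2\theta_1=0$ implies that $g\theta_2$ factors through the cone of $\theta_1$. Thus $e(V_{<0})g\theta_2=0$. Repeating the argument gives $e(V_{>0})e(V_{<0})g=0$.

**Step 3: this Euler class acts injectively.** If $V_0=V$, the class is $1$. Otherwise Theorem A holds for $(L,V_0)$ by induction.

Put $\bar L=L/\nu(\mathbb C^*)$ and $u=c_1(\xi|_L)$. Since $\langle\xi,\nu\rangle\ne0$, we have $H^*(BL)=H^*(B\bar L)[u]$. Every semisimple complex on $V_0/L$ is pulled back from $V_0/\bar L$. For two such complexes, Leray–Hirsch gives
$$\operatorname{Ext}^*_L(B_1,B_2)=\operatorname{Ext}^*_{\bar L}(B_1,B_2)\otimes\mathbb C[u],$$
compatibly with composition.

By induction, $\operatorname{Hom}^*_Z(B_1,B_2)$ is the quotient of this space by the maps factoring through negligible semisimple complexes. It therefore has the form $J\otimes\mathbb C[u]$ for an $H^*(B\bar L)$-module $J$.

Every weight of $V/V_0$ is nonzero on $\nu$. So $e(V/V_0)$ is a polynomial in $u$ whose leading coefficient is a nonzero scalar, and it acts injectively on $J\otimes\mathbb C[u]$. Since $R'K$ and $B$ are semisimple, $g=0$.

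**Step 4: conclusion.** By (3.1), each map $\operatorname{Hom}^*_{a-1}(K,K')\to\operatorname{Hom}^*_a(K,K')$ is surjective. This proves the surjectivity in Theorem A.

Suppose that $x\in\operatorname{Ext}^*_G(K,K')$ vanishes in $\operatorname{Hom}^*_a$. Apply (3.1), and then surjectivity for the pair $(K,I_aR_aK')$. We find $y\in\operatorname{Ext}^*_G(K,I_aR_aK')$ such that $x-\varepsilon y$ vanishes in $\operatorname{Hom}^*_{a-1}$. Descending on $a$, every element of the kernel factors through the unstable semisimple complex $\bigoplus_aI_aR_aK'$. ∎

## 4. Proof of Theorem B

Let $\mathcal L^L_\gamma$ denote the Lusztig sheaves of $(L,V_0)$. We use two standard computations, as in [Lu].

First, for $k\gg0$ the parabolic $P_{\gamma+k\nu}$ is the preimage in $P$ of $L\cap P_\gamma$, and $V_{\gamma+k\nu\ge0}=V_{>0}\oplus(V_0)_{\gamma\ge0}$. Hence
$$I\mathcal L_\gamma^L\cong\mathcal L_{\gamma+k\nu}\qquad(k\gg0).\tag{4.1}$$

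Second, up to shift, $R\mathcal L_\gamma$ is the direct image to $V_0$ of the dualizing complex of
$$\{(gP_\gamma,v):v\in V_{\ge0}\cap gV_{\gamma\ge0}\}.$$
Stratify this variety by the $P$-orbits on $G/P_\gamma$. The stratum of $w\in W$ is an iterated affine space bundle over $L\times_{L\cap P_{w\gamma}}(V_0)_{w\gamma\ge0}$. Therefore
$$R\mathcal L_\gamma\text{ is an iterated extension of shifts of the }\mathcal L^L_{w\gamma}.\tag{4.2}$$

The next statement is the nonabelian form of the linear programming duality in [BLPW1].

**Proposition 4.1.** *A sheaf $S\in\mathcal S$ is unstable if and only if $\xi$ is unbounded above on the set of $\gamma$ such that $S$ occurs in $\mathcal L_\gamma$.*

*Proof.* Suppose $S$ is unstable, and take $a$ minimal with $S\in\mathcal D_a$. By Proposition 2.2(4), $S$ is a composition factor of the perverse cohomology of $I_aR_aS$. Choose $\gamma$ such that $S$ occurs in $\mathcal L_\gamma$. By (4.1) and (4.2), there is $w\in W$ such that $S$ occurs in $\mathcal L_{w\gamma+k\nu_a}$ for all $k\gg0$. Since $\langle\xi,\nu_a\rangle>0$, the function $\xi$ is unbounded.

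Conversely, suppose $\xi$ is unbounded. There are only finitely many subspaces $V_{\gamma\ge0}$. So $S$ occurs in some $\mathcal L_\gamma$ for which $\xi$ is unbounded above on $\{\gamma':V_{\gamma'\ge0}=V_{\gamma\ge0}\}$. This is the set of lattice points of a rational polyhedron, whose recession cone must contain a cocharacter $\nu$ with $\langle\xi,\nu\rangle>0$. Then $X_{\gamma\ge0}\subset X_{\nu\ge0}$, and $S$ is unstable by (1.1). ∎

Let $e\in E$ be the projection onto the unstable summands of $\mathbf S$. Let $\mathcal C\subset\mathcal D$ be the thick subcategory generated by $\mathbf S$. By (4.1) and (4.2), it is stable under all $I_aR_a$. Step 4 of §3 now gives
$$\bar E=E/EeE.\tag{4.3}$$

By Theorem 1.1 and Proposition 4.1, a finite-dimensional nilpotent $E$-module corresponds to an object of $\mathcal O_C$ exactly when $e$ kills it. This proves (1).

For (2), recall that $\operatorname{Ext}^*_G(\mathcal L_\gamma,\mathcal L_{\gamma'})$ is the equivariant Borel–Moore homology of a variety stratified by vector bundles over the spaces $G/(P_\gamma\cap P_{w\gamma'})$. It is therefore pure, and purity implies formality [W2, §2], [PV]. Thus $\mathcal C\simeq\operatorname{Perf}(E)$.

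The unstable objects of $\mathcal C$ are generated by $e\mathbf S$. By Corollary 2.3 and Drinfeld's description of dg quotients [Dr], the dg endomorphism algebra of $\mathbf S$ in $\mathcal D_\xi$ is
$$E\langle t\rangle,\qquad t=ete,\quad\deg t=-1,\quad dt=e.$$

Its cohomology is graded by the number of letters $t$, and the part with no $t$ is the image of $E$. By Theorem A, all the other parts vanish. Hence the map $E\langle t\rangle\to E/EeE$ sending $t$ to zero is a quasi-isomorphism.

Finally, $\mathbf S$ generates the subcategory of $\mathcal D_\xi$ with cohomology in $\mathcal O^\circ_H$. This subcategory has a bounded $t$-structure, so it is idempotent complete. This proves (2). ∎

## 5. Smooth Higgs branches

From now on $G$ acts freely on $\mu^{-1}(0)^{ss}$. The quotient $M$ is smooth and symplectic, and is projective over $M_0=\mu^{-1}(0)/\!/G$. The *support* of an object $N$ is $SS(N)^{ss}/G\subset M$.

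### 5.1. Supports of Lusztig sheaves

The flavor induces an action $\phi$ of $\tilde G/G=\mathbb C^*$ on $M$. At a fixed point, the symplectic form pairs tangent weights $i$ and $-1-i$. So the attracting set of each component $F$ of $M^\phi$ is irreducible of dimension $\frac12\dim M$. Let $\Lambda_F$ be its closure.

The stabilizer in $\tilde G$ of a point lying over $F$ is the image of a cocharacter. Its class $\gamma_F\in\mathcal T/W$ is the *type* of $F$. The *level* of $F$ is $\ell(F)=\langle\xi,\gamma_F\rangle$. For quivers, the next lemma is closely related to the microlocal analysis in [VV].

**Lemma 5.1.** *The support of $\mathcal L_\gamma$ is a union of varieties $\Lambda_F$. If it meets $F$, then either $\ell(F)>\langle\xi,\gamma\rangle$ or $F$ has type $\gamma$. If $F$ has type $\gamma$, then $\Lambda_F$ lies in the support and is its only component meeting $F$.*

*Proof.* By (1.1) and properness of $M\to M_0$, every point of the support has a limit under $\phi$. The support is Lagrangian, which gives the first assertion.

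Semistability is detected by $\tilde G$-eigenfunctions $f$ satisfying
$$f(\gamma(t)x)=t^{\,j-k\langle\xi,\gamma\rangle}f(x)\qquad(\gamma\in\mathcal T),$$
where $k>0$ and $j\in\mathbb Q$. If $f$ is nonzero at a point of $F$, then $j/k=\ell(F)$. If $f$ is nonzero at $x\in X_{\gamma\ge0}$, then $j/k\ge\langle\xi,\gamma\rangle$. In the case of equality, $f$ is also nonzero at $\lim_{t\to0}\gamma(t)x$. This proves the second assertion.

Now let $z$ be a $\gamma$-fixed point lying over $F$, and choose $f$ with $f(z)\ne0$. Every point of the support in the affine open set $\{f\ne0\}\subset M$ has its limit in that open set. The limit map is a morphism there. So $\Lambda_F$ is the only possible component through the image of $z$.

It remains to show that $z\in SS(\mathcal L_\gamma)$. Consider
$$\pi:G\times_{P_\gamma}X_{\gamma\ge0}\to X.$$
The fiber $\pi^{-1}(z)$ is a closed $\gamma$-stable subvariety of $G/P_\gamma$. A fixed point in it has the form $lwP_\gamma$, where $l$ centralizes $\gamma$ and $w\in W$.

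For $\nu=w\gamma-\gamma$ we then have $l^{-1}z\in X_{\nu\ge0}$ and $\langle\xi,\nu\rangle=0$. The $\nu$-limit of $l^{-1}z$ is semistable and fixed by $\nu$, so freeness forces $\nu=0$. Thus the projective fiber has only one fixed point, and hence is that point.

Up to a line bundle twist, the associated graded of the filtered direct image defining $\mathcal L_\gamma$ is $\pi_*$ of a Koszul complex. This is the Koszul complex of the section of $T^*(G/P_\gamma)$ defined by $\mu$. That section is transverse at $(eP_\gamma,z)$, since $\mathfrak g_{\gamma<0}\to X/X_{\gamma\ge0}$, $y\mapsto yz$, is injective. Near $z$, the associated graded complex is therefore a single nonzero sheaf. Hence $z\in SS(\mathcal L_\gamma)$. ∎

Applying the lemma to $\gamma_{F'}$ gives
$$F\ne F',\quad F\cap\Lambda_{F'}\ne\varnothing\quad\Longrightarrow\quad\ell(F)>\ell(F').\tag{5.1}$$
For each $F$, choose a simple summand $S_F$ of $\mathcal L_{\gamma_F}$ whose support contains $\Lambda_F$.

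### 5.2. Semi-invariant sections

For an equivariant module $N$, put $\Gamma_kN=\operatorname{Hom}_G(\xi^k,N)$. It is a module over the quantum Hamiltonian reduction
$$A_k=\Big(D(V)\Big/\sum_{y\in\mathfrak g}D(V)\big(y_V-k\,d\xi(y)\big)\Big)^G.$$
For $k\gg0$, the module $\operatorname{gr}\Gamma_kN$ is the space of sections of the $k$th ample twist of the sheaf on $M$ defined by $\operatorname{gr}N$. In particular, $\Gamma_kN\ne0$ for $k\gg0$ unless $N$ is unstable.

**Lemma 5.2** (compare [MN2]). *There is $k_0$ such that, for $k\ge k_0$, the functor $\Gamma_k$ descends to the heart of $\mathcal D_\xi$ and is represented by a projective object with endomorphism ring $A_k^{op}$. Moreover, $\mathcal D_\xi$ is the bounded derived category of its heart.*

*Proof.* For a module $B$, the object $I_aB$ is computed by a de Rham complex on $G/P$. Its terms are induced from $P$-modules whose $\nu_a$-weights are bounded above independently of $B$, because $\nu_a$ acts trivially on $B$. By Frobenius reciprocity, $\Gamma_k$ kills its cohomology for $k$ large, uniformly in $B$. By Proposition 2.2(4), there is $k_0$ such that $\Gamma_k$ kills every unstable module for $k\ge k_0$.

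Let $Q_k\in\mathcal D$ be induced from the line bundle $\xi^k$ on $V/G$. Then
$$\operatorname{Hom}(Q_k,N[i])=\Gamma_k(H^iN).$$
For $k\ge k_0$ it is left orthogonal to unstable objects, so the same formula holds in $\mathcal D_\xi$.

The associated graded of $Q_k$ is the Koszul complex of $\mu$. Since $\mu$ is submersive along $\mu^{-1}(0)^{ss}$, the object $Q_k$ lies in the heart of $\mathcal D_\xi$. Every object of the heart is a quotient of a finite sum of these $Q_k$, and they have no higher Ext groups into the heart. Both assertions follow. ∎

### 5.3. Counting simple objects

Let $\mathbb T\cong\mathbb C^*$ be the Hamiltonian action generated by a positive integral multiple of $m$, and let $\sigma$ be scaling on $X$. As rational cocharacters acting on $M$,
$$\phi=m-\tfrac12\sigma.\tag{5.2}$$

Let $\mathcal O^+$ be the Serre subcategory generated by the modules on which $h$ is locally finite and whose support maps into the locus of $M_0$ contracted to $0$ by $\mathbb T$. By (5.2), $\mathcal O_H\subset\mathcal O^+$.

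The next proof deforms the Poisson trace bound of Etingof and Schedler [ES].

**Proposition 5.3.** *The number of simple objects of $\mathcal O^+$ is at most the number $n$ of components of $M^{\mathbb T}\cap M^\sigma$.*

*Proof.* Take finitely many distinct simple objects. By Lemma 5.2, for $k\gg0$ the functor $\Gamma_k$ sends them to distinct simple $A_k$-modules.

Choose good filtrations stable under $G$ and $h$. The support condition shows that the generalized $h$-eigenspaces of these modules are finite-dimensional, with eigenvalues bounded on one side.

Grade $A_k$ by $\mathbb T$, with the sign chosen so that positive degrees kill the extreme eigenspace. That eigenspace is a simple module over $A_k^0/\sum_{j>0}A_k^{-j}A_k^j$, and it determines the original module. Characters of distinct finite-dimensional simple modules are linearly independent. It therefore suffices to bound the dimension of
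$$\operatorname{Tr}(A_k)=A_k^0\Big/\Big(\sum_{j>0}A_k^{-j}A_k^j+[A_k^0,A_k^0]\Big).$$

Replace $k$ by a variable $c$ of filtration degree one. This gives a $\mathbb C[c]$-algebra $\mathcal A$ with $\operatorname{Tr}(\mathcal A)/(c-k)=\operatorname{Tr}(A_k)$. Put
$$\mathfrak X=\{(x,c):\mu(x)=c\,d\xi\},\qquad\mathcal R=\mathbb C[\mathfrak X]^G.$$
Then $\operatorname{gr}\operatorname{Tr}(\mathcal A)$ is a quotient of
$$\mathcal H=\mathcal R^0\Big/\Big(\sum_{j>0}\mathcal R^{-j}\mathcal R^j+\{\mathcal R^0,\mathcal R^0\}\Big).$$

*The module $\mathcal H$ is finite over $\mathbb C[c]$.* Its fiber at $0$ is the zeroth Poisson homology of the fixed scheme $M_0^{\mathbb T}$. This scheme has finitely many symplectic leaves, namely the components of the fixed loci in the stabilizer-type strata of $M_0$. So the fiber is finite-dimensional by [ES], whose holonomicity argument is unaffected by nilpotents. Now apply the graded Nakayama lemma.

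*Its rank is $n$.* Every point of $\mathcal M=\mathfrak X^{ss}/\!/G$ has a $\sigma$-limit in $M$. The non-free locus is closed and $\sigma$-stable, so it is empty. Hence $\mathcal M$ and $\mathcal M^{\mathbb T}$ are smooth over $\mathbb A^1$.

If $x\in X_{\nu\ge0}$, then $\langle\mu(x),\nu\rangle=0$. Thus every point with $c=1$ is semistable, and the fiber $M_1$ is affine. The zeroth Poisson homology of a smooth affine symplectic variety is its de Rham cohomology in degree equal to its complex dimension. Therefore
$$\operatorname{rank}\mathcal H=\sum_{Z_1\subset M_1^{\mathbb T}}b_{\dim Z_1}(Z_1)=\sum_{Z_0\subset M^{\mathbb T}}b_{\dim Z_0}(Z_0),$$
where the sums run over components. The second equality is constancy of cohomology in a smooth semiprojective family [HRV, Corollary 1.3.3].

On $Z_0$ we have $\phi=-\sigma/2$. So $Z_0$ is homotopy equivalent to the union of its $\phi$-attracting sets. This union is projective of pure dimension $\frac12\dim Z_0$, with one irreducible component for each component of $Z_0^\sigma$. The sum is therefore $n$.

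It follows that $\operatorname{Tr}(\mathcal A)$ is finite over $\mathbb C[c]$ of rank at most $n$. Hence $\dim\operatorname{Tr}(A_k)\le n$ for $k\gg0$. ∎

### 5.4. Proof of Theorem C(1)

The cohomology of $M$ is even, so $M$ is equivariantly formal. By Nakayama's lemma, $H^*(B\tilde G)\to H^*_\phi(M)$ is surjective. The restriction of a class from $H^*(B\tilde G)$ to a fixed point depends only on its type. By the localization theorem, distinct components of $M^\phi$ have distinct types.

By Lemma 5.1, the support of $S_F$ consists of $\Lambda_F$ and components of larger level. So the characteristic cycles of the $S_F$ on $M$ are linearly independent. This holds for every flavor.

Twist the flavor by a large power of $\mathbb T$, obtaining $\phi'$ with $M^{\phi'}=M^{\mathbb T}\cap M^\sigma$. The sheaves $S_F$ for $\phi'$ give $n$ simple objects of $\mathcal O^+$. By Proposition 5.3 these are all of them. Consequently, the simple objects of $\mathcal O^+$ have linearly independent characteristic cycles.

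The objects of $\mathcal O_H$ are supported on the Lagrangian $\bigcup_F\Lambda_F$, so they have finite length. By linear independence, $\mathcal O_H$ has at most as many simple objects as $M^\phi$ has components. The sheaves $S_F$ for $\phi$ supply that many. Hence $\mathcal O_H=\mathcal O_H^\circ$. ∎

### 5.5. Proof of Theorem C(2)

Since we use a large power of $\vartheta$, the actions $\phi$ and $\vartheta$ have the same fixed points and attracting sets.

Quantum Hamiltonian reduction identifies the heart of $\mathcal D_\xi$ with the good modules over the quantization of $M$; see [BPW, §5] and [W2, §2.3]. We use the following facts from [BLPW2, §5].

- $\mathcal O_g$ is a highest weight category whose simple objects are indexed by the fixed points.
- The support of the simple object indexed by $x$ contains $\Lambda_x$. Its other components are indexed by points below $x$ in the order generated by the relation $y\in\Lambda_x$.
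- $\mathcal O_g$ is a Serre subcategory of the good modules, and the induced functor of bounded derived categories is fully faithful.

Each $S\in\mathcal S$ is equivariant for $\vartheta$ and for scaling on $V$, and is supported on the attracting set. So it defines an object of $\mathcal O_g$.

By (5.1), the index of a simple object of $\mathcal O_g$ is the unique component of minimal level in its support. Lemma 5.1 then shows that $S_x$ is the simple object indexed by $x$. Thus $\mathcal O_g=\mathcal O_H^\circ$.

Lemma 5.2 and Theorem B now give an equivalence
$$D^b(\mathcal O_g)\simeq\operatorname{Perf}(\bar E)$$
sending the sum of the simple objects to $\bar E$. In particular, $\bar E$ is finite-dimensional.

Let $J$ be the injective hull of that sum. Its image has cohomology $\bar E^0$, concentrated in degree zero. Since $\bar E$ is nonnegatively graded and $\bar E^0$ is semisimple, higher module operations vanish for degree reasons. So the image is the dg module $\bar E^0$. Therefore
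$$\operatorname{Ext}^j_{\mathcal O_g}(J,J)=\prod_i\operatorname{Ext}^i_{\bar E}(\bar E^0,\bar E^0)_{j-i},$$
where the subscript is internal degree.

The left side vanishes for $j\ne0$. This says exactly that $\bar E$ is Koszul. For $j=0$, it identifies $\operatorname{End}(J)$ with the Ext algebra of $\bar E^0$, which is the Koszul dual of $\bar E$ and is itself Koszul. Now $\mathcal O_g$ is the module category of $\operatorname{End}(J)$, and $\mathcal O_C$ is that of $\bar E$. ∎

### 5.6. Proof of Corollary D

Let $S$ be such a sheaf on the representation space $\mathrm{Rep}_v$. Put
$$V=\mathrm{Rep}_v\oplus\bigoplus_i\operatorname{Hom}(\mathbb C^{v_i},\mathbb C^{w_i}),\qquad w=v.$$
Take the trivial flavor, and the standard stability condition for which injective framings are stable.

The pullback $S'$ of $S$ to $V$ is simple up to shift and is not unstable. Its support in $M$ lies in the projective fiber over $0\in M_0$, and hence in $\bigcup_F\Lambda_F$. The moment map for scaling vanishes on the nilpotent variety, so $S'$ is monodromic and $h$ acts locally finitely. Thus $S'\in\mathcal O_H$.

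By Theorem C(1), $S'$ occurs in some $\mathcal L_\gamma$. Restricting to zero framing, $S$ occurs in an induction product of constant sheaves on spaces $\mathrm{Rep}_{v'}$. For an acyclic quiver, each such constant sheaf is a product of Lusztig's generators. Hence $S$ is a canonical basis sheaf. ∎

**Remark.** The cohomological hypothesis in Theorem C(1) is not automatic, although Theorem A always holds. Take $G=SL_2\times\mathbb C^*$, let $\xi$ be the second projection, and let $V=\mathbb C^2\oplus\mathbb C^2\oplus(\mathbb C^2\otimes\xi)$.

Solving the moment map equations leaves pairs $(u,v)\in\mathbb C^4\times\mathbb C^4$ with $u\ne0$ and $u\cdot u=u\cdot v=0$, modulo $(u,v)\mapsto(t^{-1}u,tv+su)$. So $M$ is a vector bundle over $\mathbb P^1\times\mathbb P^1$. Thus $b_2(M)=2$, whereas $b_2(BG)=1$.
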